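\documentclass[12pt,reqno]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.2cm]{geometry}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\bA}{\mathbf A}
\newcommand{\hh}{\mathfrak h}
\newcommand{\eps}{\varepsilon}
\newcommand{\BZ}{\mathrm{BZ}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}

\title{Zero-point energy of the Wigner crystal\\ in the lowest Landau level}
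\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the formula $c_0\nu^{1/2}+c_1\nu^{3/2}+o(\nu^{3/2})$ of Lam and Girvin for the ground state energy per particle of the electron gas in the lowest Landau level at small filling factor $\nu$, and its extension to Landau level mixing. The proof combines the recently established universal optimality of the triangular lattice with a harmonic approximation that is uniform in the number of particles.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Wigner predicted in 1934 that an electron gas crystallizes when the repulsion dominates the kinetic energy \cite{Wig}. In two dimensions this regime can be reached with a strong perpendicular magnetic field \cite{LY}. The electrons are then confined to the lowest Landau level, and the only parameter left is the filling factor $\nu$, the number of electrons per flux quantum. This is the standard model of the fractional quantum Hall effect \cite{Lau}. Its ground state is expected to be a liquid at $\nu=1/3$ and a crystal for small $\nu$, and the transition is usually located by comparing the energies of the two phases.

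We consider $N$ particles at unit density on the torus $\T=\R^2/\Gamma$, where $\Gamma=\sqrt N\,\Gamma_1$ and $\Gamma_1$ is any fixed lattice of covolume one. The interaction is a mixture of the Gaussians $g_t(x)=e^{-t|x|^2}$:
\begin{equation}\label{eq:w}
w=\int_0^\infty g_t\,\sigma(t)\,dt,\qquad \sigma\ge0,\qquad 0<\int_0^\infty\frac{\sigma(t)}{1+t}\,dt<\infty .
\end{equation}
The Coulomb potential $1/|x|$ corresponds to $\sigma(t)=(\pi t)^{-1/2}$. The potentials $|x|^{-s}$ with $0<s<2$, $e^{-a|x|}/|x|$ and $(|x|^2+a^2)^{-1/2}$ are also of this form. In a uniform neutralizing background, the energy of $X=(x_1,\dots,x_N)\in\T^N$ is
\[
\cE(X)=\int_0^\infty\cE_t(X)\sigma(t)\,dt,\qquad
\cE_t(X)=\frac12\sideset{}{'}\sum_{j,k,\gamma}g_t(x_j-x_k+\gamma)-\frac{\pi N}{2t},
\]
where $\gamma\in\Gamma$ and the prime omits the terms with $j=k$, $\gamma=0$. Similarly, the energy per particle of a lattice $L$ of covolume one is
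\[
e(L)=\int_0^\infty e_t(L)\sigma(t)\,dt,\qquad e_t(L)=\frac12\sum_{a\in L\setminus\{0\}}g_t(a)-\frac{\pi}{2t}.
\]

The magnetic field is $1/h$, where $h=\nu/2\pi$ is the square of the magnetic length $\ell$. We set
\[
\bA(x)=\frac{(-x^{(2)},x^{(1)})}{2h},\qquad \Pi=-i\nabla-\bA,\qquad b=\sqrt{h/2}\,(\Pi_1+i\Pi_2),\qquad n=b^*b .
\]
Then $[\Pi_1,\Pi_2]=i/h$ and $h\Pi^2=2n+1$, so $n$ is the index of the Landau level. The magnetic translations $\tau_a\phi(x)=e^{i\bA(a)\cdot x}\phi(x-a)$ commute with $\Pi$. We always assume that the flux $N/\nu$ is an integer, and we fix phases $c_\gamma$ such that $\gamma\mapsto c_\gamma\tau_\gamma$ is a representation of $\Gamma$. The one-particle space consists of the invariant functions, with the $L^2$ norm over a period. The object of this paper is
\begin{equation}\label{eq:H}
E_N(h,\mu)=\inf\bigl\{\langle\psi,H\psi\rangle:\ \psi\text{ antisymmetric},\ \|\psi\|=1\bigr\},\qquad
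H=\frac h\mu\sum_{j=1}^Nn_j+\cE .
\end{equation}
For particles of mass $m$ and $\mu=mh^2$, the first term of $H$ is the usual kinetic energy $\sum_j\Pi_j^2/2m$, measured from the lowest level. The projected model is the case $\mu=0$: there we require $b_j\psi=0$ for all $j$, and we drop every term containing $1/\mu$. Notice that $\mu\to0$ if the field grows at fixed density and mass.

As $h\to0$ the particles should oscillate around the triangular lattice $\Lambda$ of covolume one. Its dynamical matrix is
\[
D_w(k)=\sum_{a\in\Lambda\setminus\{0\}}(1-\cos k\cdot a)\,\nabla^2w(a),\qquad k\in\BZ=\R^2/\Lambda^*,
\]
where $\Lambda^*$ is the reciprocal lattice. This matrix is nonnegative (see Section~\ref{sec:classical}), and we call its eigenvalues $\omega_L^2,\omega_T^2$. With $dk$ normalized to total mass one, the zero-point energy per particle is $hz_w(\mu)$, where
\begin{equation}\label{eq:z}
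z_w(\mu)=\int_{\BZ}Z_\mu\Bigl(\tr\sqrt{D_w(k)}\Bigr)\,dk,\qquad Z_\mu(s)=\frac{s^2}{2\bigl(1+\sqrt{1+\mu s^2}\bigr)} .
\end{equation}
The normal modes behind this formula were computed by Fukuyama \cite{Fuk} and by Bonsall and Maradudin \cite{BM}. Lam and Girvin \cite{LG} used their Gaussian ground state as a trial function in the lowest Landau level. For the Coulomb potential and $\mu=0$, the resulting prediction for the energy per particle, in units of $e^2/\ell$, is
\begin{equation}\label{eq:LG}
c_0\,\nu^{1/2}+c_1\,\nu^{3/2}+o(\nu^{3/2}),\qquad
c_0=\frac{e(\Lambda)}{(2\pi)^{1/2}},\qquad c_1=\frac{1}{4(2\pi)^{3/2}}\int_{\BZ}(\omega_L+\omega_T)^2\,dk .
\end{equation}
The numerical values in the physics literature are $c_0\approx-0.78213$ and $c_1\approx0.2410$, see \cite{LG,CM}. All these derivations assume that the state is a crystal with small displacements.

The mathematical results concern the leading order. The classical energy was shown to govern quantum dots in very strong fields in \cite{LSY}, and the dilute uniform electron gas without field in \cite{LLS}. Petrache and Serfaty \cite{PS} showed that the triangular lattice minimizes the classical Coulomb and Riesz energies if the Cohn--Kumar conjecture \cite{CK} on its universal optimality holds. A proof of universal optimality appeared in 2026 in the preprint \cite{OAI}, which comes with a Lean formalization. Muratov and Simon \cite{MS} have since announced a direct proof for the classical Coulomb energy, with rigidity estimates. We know of no rigorous identification of the term of order $\nu^{3/2}$. Our main result is the following.

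\begin{theorem}\label{thm:main}
Let $w$ be as in \eqref{eq:w} and let $\mu_0<\infty$. There is a sequence $r_N\to0$, depending only on $w$ and $\Gamma_1$, with the following property. For every $\eps>0$ there are $h_0>0$ and $N_0$ such that
\begin{equation}\label{eq:main}
-\eps h\le\frac{E_N(h,\mu)}N-e(\Lambda)-h\,z_w(\mu)\le\eps h+r_N
\end{equation}
whenever $h\le h_0$, $N\ge N_0$ and $0\le\mu\le\mu_0$. In particular, for $w=1/|x|$ and $\mu=0$, every thermodynamic limit point of the energy per particle at filling $\nu$ obeys \eqref{eq:LG} as $\nu\to0$.
\end{theorem}

The essential point is that $h_0$ does not depend on $N$. We obtain the theorem from two separate statements. The first one assumes neither symmetry nor crystalline order of the wave function. Its only input on the classical problem is the inequality of \cite{OAI}, quoted as Theorem~\ref{thm:UO} below.

\begin{theorem}[Lower bound]\label{thm:low}
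Fix $\mu\ge0$. Let $N\to\infty$ and $h\to0$ along a sequence, and let $\psi$ be any normalized $N$-particle wave functions. Then
\[
\liminf\frac{\langle\psi,H\psi\rangle-Ne(\Lambda)}{hN}\ge z_w(\mu).
\]
\end{theorem}

The second one shows that the bound is attained by fermions, on tori of any shape.

\begin{theorem}[Recovery sequence]\label{thm:rec}
There are lattices $\Lambda_N\supset\Gamma$ of covolume one with $e(\Lambda_N)\to e(\Lambda)$ such that the following holds. For every $\mu\ge0$ and every sequence along which $N\to\infty$ and $h\to0$, there are normalized antisymmetric $\psi$ with
\[
\limsup\frac{\langle\psi,H\psi\rangle-Ne(\Lambda_N)}{hN}\le z_w(\mu).
\]
\end{theorem}

\paragraph{Harmonic approximation in high dimension.}
In fixed dimension, the first correction to the minimum of a potential is described by the harmonic approximation \cite{Sim}. For operators such as the projection of $\cE$ on the lowest Landau level, it is described by Melin's inequality \cite{Mel} and its Toeplitz version \cite{Del}. Colombo, Di Marino and Stra \cite{CDS} identify the correction for Schr\"odinger operators with no assumption on the shape of the set of minimizers. We take two devices from their paper: the lower bound by a square completion and an integration by parts, and trial states obtained by shifting a degenerate Hessian and truncating the corresponding Gaussian. All these results localize the whole configuration near a minimizer. This is not possible when $N\to\infty$ first, because an energy excess of order $hN$ leaves room for an extensive number of defects. Sj\"ostrand's estimates \cite{Sj} are uniform in the dimension, but they concern a single nondegenerate well, whereas here the phonons have no gap.

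\paragraph{The role of correlations.}
The Hartree--Fock crystal of Maki and Zotos \cite{MZ} places an independent coherent state at each site. It gives the coefficient $\frac12(2\pi)^{-3/2}\int_{\BZ}(\omega_L^2+\omega_T^2)\,dk\approx0.2823$, which exceeds $c_1$ by $\frac14(2\pi)^{-3/2}\int_{\BZ}(\omega_L-\omega_T)^2\,dk$. Theorem~\ref{thm:main} says that the Gaussian correlations of \cite{LG} achieve this gain and that no other state does better at this order.

\paragraph{Open questions.}
Our method gives no rate for the remainder. The next term is expected to be of order $\nu^{5/2}$ and to involve anharmonic effects \cite{EC,CM}. Proposition~\ref{prop:local} shows that low energy states are locally triangular, but we do not prove long-range order at fixed $\nu$.

\paragraph{Outline of the paper.}
In Section~\ref{sec:classical} we reduce the lower bound to a smooth potential, and we show that a typical particle of a low energy state sees a triangular lattice. Section~\ref{sec:low} contains the main argument. It uses forces instead of displacements, so that no reference lattice is needed. We move all the particles with a reasonable environment by one regularized Newton step. Since the energy cannot drop below $Ne(\Lambda)$, the excess energy is at least $\frac12|\xi|^2$, where $\xi$ is, roughly, the force multiplied by the inverse square root of the Hessian. An uncertainty inequality bounds the mean of $|\xi|^2$ from below by traces of polynomials in the Hessian. Each particle gives a bounded contribution to these traces, so defects of small density are negligible.

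In Section~\ref{sec:gauss} we truncate the Gaussian state of the phonons. Functions in a Landau level cannot have compact support, so the truncation acts on occupation numbers. In Section~\ref{sec:rec} we transplant this state to orthonormal orbitals on the torus and antisymmetrize it. The theorems are proved in Section~\ref{sec:proof}, and two elementary lemmas in the Appendix.

Constants $C,c>0$ never depend on $N$, on $h$ or on the configuration. They may depend on $w,\Gamma_1,\mu$ and on the parameters fixed earlier in the argument.

\section{The classical energy and its almost minimizers}\label{sec:classical}

Let $d=(2/\sqrt3)^{1/2}$ be the minimal distance in $\Lambda$, let $B_R$ be the disk of radius $R$, and let $|x|_\T=\operatorname{dist}(x,\Gamma)$. We use the Gaussian case of the main theorem of \cite{OAI}.

\begin{theorem}[\cite{OAI}]\label{thm:UO}
Let $\mathcal C\subset\R^2$ be locally finite with $\#(\mathcal C\cap B_R)/(\pi R^2)\to1$. Then for every $t>0$
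\[
\liminf_{R\to\infty}\frac1{\#(\mathcal C\cap B_R)}\sum_{\substack{x,y\in\mathcal C\cap B_R\\ x\ne y}}g_t(x-y)\ \ge\sum_{a\in\Lambda\setminus\{0\}}g_t(a).
\]
\end{theorem}

We apply it to the periodic set $\{x_j+\gamma\}$, as in \cite{PS}, and treat coinciding particles by continuity. On every torus of area $N$ we obtain
\begin{equation}\label{eq:UO}
\cE_t(X)\ge Ne_t(\Lambda)\qquad\text{for all }t>0,\ X\in\T^N .
\end{equation}
On $\R^2/p\Lambda$, $p\in\mathbb N$, equality holds at the lattice, so the Hessian of $\cE_t$ is nonnegative there. This gives $D_{g_t}(k)\ge0$ for $k\in p^{-1}\Lambda^*$, and by density for all $k$. Hence $D_w\ge0$.

The next lemma, proved in the Appendix, controls the lattice sums. Define
\[
W_t(x)=\sum_{\gamma\in\Gamma}g_t(x+\gamma)-\frac\pi{tN},\qquad W=\int_0^\infty W_t\,\sigma(t)\,dt,
\]
so that $\cE=\sum_{j<k}W(x_j-x_k)$ up to an additive constant.

\begin{lemma}\label{lem:sums}
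\begin{enumerate}
\item[(i)] If $L$ has covolume one and minimal distance at least $d/2$, then for $p=2,3$
\[
|e_t(L)|+\sum_{a\in L\setminus\{0\}}\ \sup_{|y|\le|a|/2}|\nabla^pg_t(a+y)|\le\frac C{1+t}.
\]
\item[(ii)] We have $|W(x)|\le C+Cw(x/2)$ if $|x|=|x|_\T$, and $|\nabla W(x)|+|\nabla^2W(x)|\le C$ if $|x|_\T\ge d/2$. Moreover $\nabla^pW=\sum_\gamma\nabla^pw(\cdot+\gamma)$ outside $\Gamma$ for $p=2,3$.
\end{enumerate}
\end{lemma}

Since \eqref{eq:UO} holds for each $t$ separately, we can discard the singularity and the tail of $w$ in a lower bound. For $T$ large let
\begin{equation}\label{eq:U}
v=\int_{1/T}^Tg_t\,\sigma(t)\,dt,\qquad \cU=\int_{1/T}^T\bigl(\cE_t-Ne_t(\Lambda)\bigr)\sigma(t)\,dt .
\end{equation}
Then $v$ is a positive Schwartz function and
\begin{equation}\label{eq:Upos}
0\le\cU\le\cE-Ne(\Lambda).
\end{equation}
By Lemma~\ref{lem:sums}, $D_v\to D_w$ uniformly as $T\to\infty$, hence $z_v(\mu)\to z_w(\mu)$. We keep $T$ fixed until Section~\ref{sec:proof}.

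We call \emph{points} the elements of the family $\{x_k+\gamma\}$, counted with multiplicity. With the weight $\lambda(y)=(1+|y|^2)^{-2}$, the \emph{environment} of the particle $j$ is the finite measure
\[
\mathfrak m_{X,j}=\sum_{k,\gamma}\lambda(x_k+\gamma-x_j)\,\delta_{x_k+\gamma-x_j}.
\]

\begin{proposition}\label{prop:local}
Let $N\to\infty$, let $X\in\T^N$ be random with $\E\,\cU=o(N)$, and let $j$ be uniform in $\{1,\dots,N\}$ and independent of $X$. There are sets $\mathcal G_N$ with $\mathbb P((X,j)\in\mathcal G_N)\to1$ such that every sequence of pairs $(X,j)\in\mathcal G_N$ has a subsequence along which $\mathfrak m_{X,j}$ converges narrowly to $\sum_{a\in L}\lambda(a)\delta_a$, where $L$ is a rotation of $\Lambda$.
\end{proposition}

\begin{proof}
\emph{Step 1: counting pairs.} Let $P$ be the number of pairs made of a particle and another point at distance at most $d/2$. Since $v>0$, we have $P\le C(\cU+N)$, so $\E P\le CN$. For $J\subset\{1,\dots,N\}$ let $n(J,R)$ be the number of pairs made of a particle of $J$ and a point at distance at most $R$. Tile $\T$ with congruent parallelograms of fixed shape and diameter between $c$ and $d/2$. If the cell $Q$ contains $n_Q^J$ particles of $J$, then $\sum_Q(n^J_Q)^2\le|J|+P$. In the plane, each cell is within distance $R$ of at most $C(1+R)^2$ cells. By Cauchy--Schwarz,
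\begin{equation}\label{eq:count}
n(J,R)\le C(1+R)^2\sqrt{(|J|+P)(N+P)} .
\end{equation}

\emph{Step 2: the distribution of distances.} Define measures on $[0,\infty)$ by
\[
p_N=\frac1N\,\E\sideset{}{'}\sum_{i,k,\gamma}\delta_{|x_i-x_k+\gamma|},\qquad p_\Lambda=\sum_{a\in\Lambda\setminus\{0\}}\delta_{|a|}.
\]
By \eqref{eq:count}, $p_N([0,R])\le C(1+R)^2$. If $p$ is a vague limit point of $p_N$, then along the corresponding subsequence
\[
\frac{\E\,\cE_t}N-e_t(\Lambda)\longrightarrow f(t):=\frac12\int e^{-tr^2}\,d(p-p_\Lambda)(r).
\]
By \eqref{eq:UO} and Fatou's lemma, $f\ge0$ and $\int_{1/T}^Tf\sigma\,dt=0$. So the analytic function $f$ vanishes on a set of positive measure, and therefore everywhere. Uniqueness of the Laplace transform gives $p=p_\Lambda$, that is, $p_N\to p_\Lambda$ vaguely. In particular $\E P=o(N)$, and \eqref{eq:count} shows that
\begin{equation}\label{eq:few}
\E|J|=o(N)\quad\Longrightarrow\quad\E\,n(J,R)=o(N)\ \text{ for every fixed }R .
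\end{equation}

\emph{Step 3: six neighbors.} Fix $0<\eps<d/100$. The \emph{neighbors} of a point are the other points at distance at most $3d/2$. A point is \emph{$\eps$-regular} if it has exactly six neighbors, all at a distance in $(d-\eps,d+\eps)$. Let $J_1$ be the set of particles having a neighbor at a distance outside this interval. Since $3d/2<\sqrt3d$, Step 2 gives $\E|J_1|=o(N)$. Let $J_2$ consist of $J_1$ and its neighbors. Applying \eqref{eq:few} twice, we get $\E|J_2|=o(N)$ and $\E\,n(J_2,3d/2)=o(N)$.

The neighbors of a particle outside $J_2$ lie in a thin annulus of radius $d$ and have mutual distances larger than $d-\eps$, so there are at most six of them. The average number of neighbors tends to $p_\Lambda([0,3d/2])=6$. Hence the expected number of particles that are not $\eps$-regular is $o(N)$.

\emph{Step 4: conclusion.} By \eqref{eq:few} and a diagonal argument, there are $R_N\to\infty$ and $\eps_N\to0$ such that, with probability tending to one, all points within distance $R_N$ of $x_j$ are $\eps_N$-regular. The growth bound on $p_N$ gives $\E\,\mathfrak m_{X,j}(B_{R_N}^c)\le CR_N^{-2}$, so also $\mathfrak m_{X,j}(B_{R_N}^c)\le1/R_N$ with probability tending to one. Let $\mathcal G_N$ be the set where both properties hold.

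On $\mathcal G_N$ the points within distance $R_N$ of $x_j$ are $d/2$-separated, so the environments are bounded and tight. Any limit is $\sum_{a\in L}\lambda(a)\delta_a$, where $L\ni0$ is a $d$-separated set in which every point has six others at distance $d$. As in the sticky disk model \cite{HR}, these six points form a regular hexagon, and adjacent hexagons share vertices. Thus $L$ contains a rotation of $\Lambda$. It contains no other point, because the covering radius of $\Lambda$ is $d/\sqrt3<d$.
\end{proof}

\section{Lower bound on the zero-point energy}\label{sec:low}

We use smooth functions $M$ on $\T^N$ whose values are $N\times N$ matrices, with entries $M_{jk}$ that are either scalars or $2\times2$ blocks. A scalar matrix acts on $\R^{2N}$ as $M\otimes I_2$. Set
\[
\|M\|_0=\sup_X\max\Bigl\{\max_j\sum_k|M_{jk}|,\ \max_k\sum_j|M_{jk}|\Bigr\},\qquad \|M\|_1=\|M\|_0+\|M'\|_0,
\]
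where $M'_{jk}=\sum_{l=1}^N\sum_{\alpha=1}^2|\partial_{l\alpha}M_{jk}|$. Both norms are submultiplicative, and by the Schur test $\|M\|_0$ bounds the operator norm. For a block matrix we write $\tr_2M$ for the scalar matrix $(\tr M_{jk})_{j,k}$.

\subsection{A Newton step with local cutoffs}

Let $F=\nabla\cU$ and $\cH=\nabla^2\cU$. Put $\lambda_{jk}=\sum_\gamma\lambda(x_j-x_k+\gamma)$, $m_j=\sum_k\lambda_{jk}$ and $m_*=\sum_{a\in\Lambda}\lambda(a)$. We have $|\nabla\lambda|\le C\lambda$ and $\sup_{|y|\le2}|\nabla^pv(x+y)|\le C\lambda(x)$ for $p\le3$. Consequently
\begin{equation}\label{eq:mj}
\sum_l|\nabla_lm_j|+\sum_k|\cH_{jk}|+\sum_{k,l}|\nabla_l\cH_{jk}|\le Cm_j .
\end{equation}
Fix a smooth $\theta:\R\to[0,1]$ equal to $1$ on $(-\infty,2]$ and to $0$ on $[3,\infty)$. For $\eta>0$ define
\[
\chi_j=\theta(m_j/m_*)\,\theta(|F_j|^2/\eta^2),\qquad\chi=\diag(\chi_j),\qquad\cA=\chi\cH\chi .
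\]
On the support of $\chi_j$ we have $m_j\le3m_*$ and $|F_j|\le2\eta$. By \eqref{eq:mj} and the symmetry of $\cA$,
\begin{equation}\label{eq:Abounds}
\sum_l|\nabla_l\chi_j|\le C_\eta,\qquad\|\cA\|_1\le C_\eta,\qquad\|\cA\|_0\le K,
\end{equation}
where $K$ does not depend on $\eta$. The rows of $\chi\cH$ also have bounded sums. We take $K$ so large that $D_v(k)\le K$ for all $k$.

\begin{lemma}\label{lem:newton}
For every $\eps>0$ there are a real polynomial $q$ and $\eta>0$, independent of $N$, such that $|sq(s)-\sqrt s|\le\eps$ on $[0,K]$ and
\begin{equation}\label{eq:newton}
\cU\ge\tfrac12|\xi|^2\quad\text{on }\T^N,\qquad\text{where }\xi=q(\cA)\chi F .
\end{equation}
\end{lemma}

\begin{proof}
Take $\delta>0$ with $\sqrt{2\delta}<\eps$. The function $q_0(s)=(|s|+2\delta)^{-1/2}$ satisfies $|sq_0(s)-\sqrt s|\le\sqrt{2\delta}$ for $s\ge0$, and $q_0(s)^2(s+\delta)<1$ for all $s$. Any polynomial $q$ close enough to $q_0$ on $[-K,K]$ has the first property in the statement and satisfies
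\begin{equation}\label{eq:q}
q(s)^2(s+\delta)\le1\qquad\text{for }|s|\le K .
\end{equation}
Let $\zeta=q(\cA)\xi$ and $Y=\chi\zeta$. Then
\[
F\cdot Y=|\xi|^2,\qquad Y\cdot\cH Y=\zeta\cdot\cA\zeta,\qquad\max_j|Y_j|\le2\eta\|q(\cA)\|_0^2\le C_q\eta,
\]
with $C_q$ independent of $\eta$. If $C_q\eta\le1$, the remainder in the second order Taylor expansion of $\cU(X-Y)$ is at most
\[
C\sum_{j,k}\lambda_{jk}|Y_j-Y_k|^3\le C\sum_jm_j|Y_j|^3\le CC_q\eta\,|\zeta|^2,
\]
because $Y_j=0$ unless $m_j\le3m_*$. Choose $\eta$ so that this is at most $\frac\delta2|\zeta|^2$. By \eqref{eq:Upos} and \eqref{eq:q},
\[
0\le\cU(X-Y)\le\cU(X)-|\xi|^2+\tfrac12\,\xi\cdot q(\cA)^2(\cA+\delta)\xi\le\cU(X)-\tfrac12|\xi|^2 .\qedhere
\]
\end{proof}

No positivity of $\cA$ was needed, which is why the lemma holds for configurations with defects.

\subsection{A magnetic uncertainty inequality}

\begin{lemma}\label{lem:unc}
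Let $\xi:\T^N\to\R^{2N}$ be smooth, and let $S,G$ be smooth, commuting, real symmetric scalar matrices with
\begin{equation}\label{eq:SG}
G>0,\qquad\mu G<1,\qquad S^2\le G(1-\mu G).
\end{equation}
Let $\psi$ be normalized with $\cK=\sum_j\|b_j\psi\|^2<\infty$, and $\cK=0$ if $\mu=0$. If $\E$ is the expectation with respect to $|\psi|^2$, then
\[
\frac\cK\mu+\frac1{2h}\E|\xi|^2\ge\E\bigl[\dv(S\xi)-\tr G\bigr]-\|G\|_1\sqrt{hN(N+2\cK)} .
\]
\end{lemma}

\begin{proof}
Functions in the lowest level are smooth, and for $\mu>0$ we may assume $\psi$ smooth by density. Let $p=(\Pi_j\psi)_j$, $\alpha=(b_j\psi)_j$ and $\beta=(b_j^*\psi)_j$. Since $\nabla|\psi|^2=-2\operatorname{Im}(\bar\psi p)$, an integration by parts gives
\[
\E\dv(S\xi)=2\operatorname{Im}\int\bar\psi\;\xi\cdot Sp .
\]
For $e\in\R^2$, identified with a complex number, $2e\cdot p_j=\sqrt{2/h}\,(\bar e\alpha_j+e\beta_j)$. At a fixed $X$, take components in a real orthonormal basis of $\R^N$ that diagonalizes $S$ and $G$, with eigenvalues $S_i,G_i$. Then
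\[
2|\bar\psi\;\xi\cdot Sp|\le\sqrt{\frac2h}\sum_i|\xi_i\psi|\,|S_i|\,(|\alpha_i|+|\beta_i|)\le\frac{|\xi|^2|\psi|^2}{2h}+\sum_iS_i^2(|\alpha_i|+|\beta_i|)^2 .
\]
For $\mu>0$, Cauchy--Schwarz and \eqref{eq:SG} give
\[
S_i^2(|\alpha_i|+|\beta_i|)^2\le G_i(1-\mu G_i)\Bigl(\frac{|\alpha_i|^2}{\mu G_i}+\frac{|\beta_i|^2}{1-\mu G_i}\Bigr)=\frac{|\alpha_i|^2}\mu+G_i\bigl(|\beta_i|^2-|\alpha_i|^2\bigr).
\]
For $\mu=0$ we have $\alpha=0$ and $S_i^2\le G_i$, so the same bound holds without its first term. Thus
\[
\E\dv(S\xi)\le\frac1{2h}\E|\xi|^2+\frac\cK\mu+\mathcal I,\qquad\mathcal I=\int\bigl(\bar\beta\cdot G\beta-\bar\alpha\cdot G\alpha\bigr).
\]
Now $\bar\beta_j\beta_k-\bar\alpha_j\alpha_k=ih(\bar p_{j2}p_{k1}-\bar p_{j1}p_{k2})$. Integrating by parts and using the symmetry of $G$, we find
\[
\mathcal I=ih\sum_{j,k}\bigl\langle\psi,G_{jk}[\Pi_{j2},\Pi_{k1}]\psi\bigr\rangle+h\sum_{j,k}\bigl\langle\psi,\bigl((\partial_{j2}G_{jk})\Pi_{k1}-(\partial_{j1}G_{jk})\Pi_{k2}\bigr)\psi\bigr\rangle .
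\]
The commutator is $-i\delta_{jk}/h$, so the first term equals $\E\tr G$. The second is bounded by $h\|G\|_1\sum_k\|\Pi_k\psi\|$. We conclude by Cauchy--Schwarz, since $h\sum_k\|\Pi_k\psi\|^2=N+2\cK$.
\end{proof}

\subsection{Limit of the traces}

Fix $q,\eta,\xi$ as in Lemma~\ref{lem:newton} and define
\[
\Sigma=\tr_2\bigl(\cA\,q(\cA)\bigr),\qquad s(k)=\tr\bigl(D_v(k)\,q(D_v(k))\bigr).
\]
The scalar matrix $\Sigma$ is real and symmetric. By \eqref{eq:Abounds}, every fixed polynomial in $\Sigma$ or in $\cA$ has bounded norm $\|\cdot\|_1$.

\begin{lemma}\label{lem:traces}
Let $S,G$ be real polynomials, and let $X$ be as in Proposition~\ref{prop:local}. Then
\[
\frac1N\,\E\bigl[\dv(S(\Sigma)\xi)-\tr G(\Sigma)\bigr]\longrightarrow\int_{\BZ}\bigl[s(k)S(s(k))-G(s(k))\bigr]\,dk .
\]
\end{lemma}

\begin{proof}
Let $M=S(\Sigma)q(\cA)$, so that $S(\Sigma)\xi=M\chi F$. By \eqref{eq:Abounds} we have $\sum_j|\nabla_j(M_{jk}\chi_k)|\le C$, and this sum vanishes when $|F_k|>2\eta$. Therefore
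\[
\bigl|\dv(M\chi F)-\tr(M\chi\cH)\bigr|\le C\sum_k\min\{|F_k|,1\}.
\]
The quantities $\min\{|F_j|,1\}$, $\tr(M\chi\cH)_{jj}$ and $G(\Sigma)_{jj}$ are uniformly bounded. By Proposition~\ref{prop:local}, it suffices to compute their limits along a sequence $(X,j)$ whose environments converge to that of a rotation $L$ of $\Lambda$.

For each $a\in L$ and $N$ large, let $j(a)$ be the particle having a periodic copy at $x_j+a+o(1)$. Different $a$ eventually give different particles, because the minimal distance in $\Gamma$ diverges. Since $\lambda(\cdot-a)/\lambda$ is bounded and continuous, the environment of $j(a)$ has the same limit as that of $j$. Hence $m_{j(a)}\to m_*$ and $F_{j(a)}\to\sum_{b\in L\setminus\{0\}}\nabla v(b)=0$. In particular $\chi_{j(a)}=1$ eventually.

Say that a sequence of matrices $B^N$ \emph{converges} to a matrix $B$ indexed by $L$ if, for all $a,b\in L$,
\[
B^N_{j(a)j(b)}\to B_{ab}\qquad\text{and}\qquad\lim_{R\to\infty}\limsup_{N\to\infty}\sum_{k\notin j(L\cap B_R)}|B^N_{j(a)k}|=0 .
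\]
Among matrices with uniformly bounded row sums, this convergence is preserved by sums, products and $\tr_2$. As $|\nabla^2v|\le C\lambda$, both $\chi\cH$ and $\cA$ converge to the Hessian of the lattice $L$. Up to a rotation, which does not affect traces, this is the convolution operator with symbol $D_v(k)$. Thus $\Sigma$ converges to the convolution with symbol $s(k)$, and
\[
\tr(M\chi\cH)_{jj}\to\int_{\BZ}S(s(k))\,s(k)\,dk,\qquad G(\Sigma)_{jj}\to\int_{\BZ}G(s(k))\,dk .\qedhere
\]
\end{proof}

\section{Truncation of Gaussian states}\label{sec:gauss}

In this section the field is equal to one and the one-particle space is $L^2(\R^2)$, with variable $y$. The oscillator $\cN=-\Delta+|y|^2/4-1$ has spectrum $\{0,1,2,\dots\}$ and commutes with $n$. Its normalized ground state $f_0\propto e^{-|y|^2/4}$ lies in the lowest Landau level. For an integer $M\ge2$, let $\hh_M$ be the range of $P=\mathbf 1_{\cN\le M}$.

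\begin{lemma}\label{lem:mode}
Let $D$ be a positive definite $2\times2$ matrix. There is a normalized Gaussian $\varphi$, lying in the lowest Landau level if $\mu=0$, such that
\[
\Bigl\langle\varphi,\Bigl(\frac n\mu+\frac12\,y\cdot Dy\Bigr)\varphi\Bigr\rangle=Z_\mu\bigl(\tr\sqrt D\bigr).
\]
\end{lemma}

\begin{proof}
After a rotation $D=\diag(\alpha^2,\beta^2)$ with $\alpha,\beta>0$. Let $s=\alpha+\beta$, $r=\sqrt{1+\mu s^2}$ and
\begin{equation}\label{eq:phi}
\varphi(y)\propto\exp\Bigl(-\frac r{2s}(\alpha y_1^2+\beta y_2^2)+i\,\frac{\beta-\alpha}{2s}\,y_1y_2\Bigr).
\end{equation}
Then $(\Pi_1+i\Pi_2)\varphi=\frac{r-1}s(i\alpha y_1-\beta y_2)\varphi$, which vanishes if $\mu=0$. We get $\langle y\cdot Dy\rangle=s^2/(2r)$ and $\langle n\rangle=(r-1)^2/(4r)$. Since $\mu s^2=r^2-1$, the energy is $\frac{s^2}{4r}\bigl(\frac{r-1}{r+1}+1\bigr)=Z_\mu(s)$.
\end{proof}

\begin{proposition}\label{prop:trunc}
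Let $0<\delta<1$ and $\cD=O^T\diag(D_1,\dots,D_N)\,O$, where $O$ is a real orthogonal scalar matrix and the $D_i$ are real symmetric $2\times2$ matrices. Assume that $D_i\ge-\delta/2$ and $\|\cD\|_0\le C_0$. For every $M$ there is a density matrix $\varrho$ on $\hh_M^{\otimes N}$, supported in the lowest Landau level if $\mu=0$, such that
\[
\tr\varrho\Bigl(\frac1\mu\sum_jn_j+\frac12\,y\cdot\cD y\Bigr)\le\sum_iZ_\mu\bigl(\tr\sqrt{D_i+\delta}\bigr)+\frac{C_\delta N}{\sqrt M},
\]
where $C_\delta$ depends only on $\delta,\mu,C_0$.
\end{proposition}

\begin{proof}
Let $\varphi_i$ be the Gaussian \eqref{eq:phi} for $D_i+\delta$, and let $\Psi(y)=\prod_i\varphi_i((Oy)_i)$. The operators $b_j$ transform linearly under $O$, so $\sum_jn_j$ is invariant. By Lemma~\ref{lem:mode}, $\Psi$ satisfies the required bound with no error term.

We have $\Psi\propto e^{-y\cdot Qy}$ with $Q$ complex symmetric, of operator norm at most $C_\delta$, and $\operatorname{Re}Q\ge c_\delta$. Hence $\cN_j\Psi/\Psi$ is a quadratic polynomial, with bounded coefficients, in $y_j$ and $(Qy)_j$. Under $|\Psi|^2$ these are Gaussian variables of bounded variance, so
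\begin{equation}\label{eq:N2}
\|(\cN_j+1)\Psi\|\le C_\delta .
\end{equation}
We obtain $\varrho$ from $|\Psi\rangle\langle\Psi|$ by applying to each particle the trace preserving, completely positive map
\[
\Theta(\rho)=P\rho P+\tr\bigl((1-P)\rho\bigr)\,|f_0\rangle\langle f_0| .
\]
Its adjoint is $\Theta^*(B)=PBP+\langle f_0,Bf_0\rangle(1-P)$. In particular $\Theta^*(n)=nP\le n$, so the kinetic energy does not increase, and the lowest level is preserved.

A coordinate $y^\alpha$ changes $\cN$ by $\pm1$ and is bounded relative to $(\cN+1)^{1/2}$. Therefore $\Theta^*(y^\alpha)-y^\alpha=Py^\alpha P-y^\alpha$ vanishes on $\{\cN<M\}$. Similarly, $\Theta^*(y^\alpha y^\beta)-y^\alpha y^\beta$ has matrix elements only between levels $\cN\ge M-1$. By \eqref{eq:N2},
\[
\bigl\|(\Theta^*(y_j^\alpha)-y_j^\alpha)\Psi\bigr\|\le\frac{C_\delta}{\sqrt M},\qquad
\bigl|\bigl\langle\Psi,(\Theta^*(y_j^\alpha y_j^\beta)-y_j^\alpha y_j^\beta)\Psi\bigr\rangle\bigr|\le\frac{C_\delta}M .
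\]
For $j\ne k$ we have $\tr\varrho\,y_j^\alpha y_k^\beta=\langle\Theta^*(y_j^\alpha)\Psi,\Theta^*(y_k^\beta)\Psi\rangle$. So every second moment changes by at most $C_\delta/\sqrt M$, and the bound on $\|\cD\|_0$ concludes the proof.
\end{proof}

\section{Construction of the recovery sequence}\label{sec:rec}

\subsection{Choice of the lattice}\label{sec:lattice}

In general $\Gamma$ is not contained in a rotation of $\Lambda$. We use the equidistribution of Hecke points \cite{COU}: for a fixed planar lattice, the similarity classes of its sublattices with cyclic quotient of order $N$ equidistribute in the modular surface as $N\to\infty$. In particular we can choose sublattices $\Gamma'\subset\Gamma$ of index $N$ whose shapes converge to that of $\Lambda$. Then $\Lambda_N=N^{-1}\Gamma'$ contains $\Gamma$, has covolume one, and
\[
\Lambda_N=R_NT_N\Lambda,\qquad R_N\in SO(2),\qquad T_N\to I .
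\]
For large $N$ its minimal distance is at least $d/2$. By Lemma~\ref{lem:sums} and dominated convergence, $e(\Lambda_N)\to e(\Lambda)$.

Let $a_1,\dots,a_N$ represent $\Lambda_N/\Gamma$. Then $\cE(a_1,\dots,a_N)=Ne(\Lambda_N)$, and this configuration is a critical point of $\cE$, because $W$ is even and $\Lambda_N/\Gamma$ is a group. Its Hessian $\cD$ satisfies $\|\cD\|_0\le C$ by Lemma~\ref{lem:sums}. It is the convolution on $\Lambda_N/\Gamma$ with an even kernel of real symmetric matrices. The real Fourier basis therefore puts it in the form required by Proposition~\ref{prop:trunc}, with blocks
\[
D^N(k)=\sum_{a\in\Lambda_N\setminus\{0\}}(1-\cos k\cdot a)\nabla^2w(a),\qquad k\in\Gamma^*/\Lambda_N^* .
\]
Let $k'=(R_NT_N)^Tk$. By Lemma~\ref{lem:sums} again, $R_N^TD^N(k)R_N-D_w(k')\to0$ uniformly. The vectors $k'$ form a subgroup of $\BZ$ whose mesh tends to zero. Hence, for fixed $\delta>0$, we have $D^N(k)\ge-\delta/2$ when $N$ is large, and
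\begin{equation}\label{eq:riemann}
\frac1N\sum_kZ_\mu\Bigl(\tr\sqrt{D^N(k)+\delta}\Bigr)\longrightarrow\int_{\BZ}Z_\mu\Bigl(\tr\sqrt{D_w(k)+\delta}\Bigr)\,dk .
\end{equation}

\subsection{Construction of the antisymmetric state}

Fix $\delta$ and $M$, and let $\varrho$ be given by Proposition~\ref{prop:trunc} for the matrix $\cD$. Let $(f_\alpha)$ be an orthonormal basis of $\hh_M$ made of eigenfunctions of $n$, and put $f_\alpha^h=h^{-1/2}f_\alpha(\cdot/\sqrt h)$. Let $\mathcal V=\{u:|u|=|u|_\T\}$ be the Voronoi cell of $\Gamma$. The following orbitals are built in the Appendix.

\begin{lemma}\label{lem:orb}
For $h$ small and $N$ large there is an orthonormal family $(\phi_{j\alpha})$ in the one-particle space of the torus such that $\phi_{j\alpha}$ lies in the same Landau level as $f_\alpha$ and
\begin{equation}\label{eq:orb}
\bigl|\phi_{j\alpha}(a_j+u)-e^{i\bA(a_j)\cdot u}f^h_\alpha(u)\bigr|\le Ce^{-c/h}e^{-|u|}\qquad\text{for }u\in\mathcal V .
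\end{equation}
\end{lemma}

Each $f_\alpha$ is a polynomial times $e^{-|y|^2/4}$. Hence $|\phi_{j\alpha}(a_j+u)|\le\Phi(u)$ on $\mathcal V$, where $\Phi(u)=Ch^{-1/2}e^{-|u|^2/(5h)}+Ce^{-c/h}e^{-|u|}$. With new constants,
\begin{equation}\label{eq:Phi}
\Phi(u)\le Ch^{-1/2}e^{-|u|}\ \text{ for all }u,\qquad\Phi(u)\le Ce^{-c/h}e^{-|u|}\ \text{ for }|u|\ge d/8 .
\end{equation}

Let $\varrho^\otimes$ and $\varrho^\wedge$ be the images of $\varrho$ under the isometries that send $f_{\alpha_1}\otimes\dots\otimes f_{\alpha_N}$ to
\[
\phi_{1\alpha_1}\otimes\dots\otimes\phi_{N\alpha_N}\qquad\text{and}\qquad\phi_{1\alpha_1}\wedge\dots\wedge\phi_{N\alpha_N},
\]
respectively. Orbitals at different sites are orthogonal. So in the expansion of the antisymmetrization only the identity contributes to a one-body operator, and only the identity and the transposition $U_{jk}$ contribute to $W(x_j-x_k)$. This gives
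\begin{equation}\label{eq:slater}
\tr\varrho^\wedge\sum_jn_j=\tr\varrho\sum_jn_j,\qquad
\tr\varrho^\wedge\cE=\tr\varrho^\otimes\cE-\sum_{j<k}\tr\varrho^\otimes W(x_j-x_k)U_{jk}.
\end{equation}
In particular $\varrho^\wedge$ is supported in the lowest Landau level if $\mu=0$.

\subsection{Potential energy of the recovery sequence}

\begin{proposition}\label{prop:pot}
For fixed $\delta$ and $M$, $h$ small and $N$ large,
\[
\Bigl|\tr\varrho^\wedge\cE-Ne(\Lambda_N)-\frac h2\tr\varrho\,(y\cdot\cD y)\Bigr|\le CNh^{3/2}.
\]
\end{proposition}

\begin{proof}
Let $r_{jk}=|a_j-a_k|_\T$, so that $r_{jk}\ge d/2$ for $j\ne k$ and $\sum_ke^{-r_{jk}/4}\le C$. The two-particle reduced density matrices of $\varrho$ have a fixed size and entries bounded by one. Moreover $w$ is locally integrable and bounded at infinity, so Lemma~\ref{lem:sums}(ii) gives
\begin{equation}\label{eq:Wint}
\sup_x\int_{\mathcal V}|W(x-u)|\,e^{-|u|/2}\,du\le C .
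\end{equation}

\emph{Step 1: exchange terms.} Every $x\in\T$ is at distance at least $r_{jk}/2$ from $a_j$ or from $a_k$. By \eqref{eq:Phi},
\[
|\phi_{j\alpha}(x)\phi_{k\beta}(x)|\le Ce^{-c/h}e^{-r_{jk}/2}e^{-|x-a_j|_\T/2}.
\]
With \eqref{eq:Wint}, the exchange term of the pair $(j,k)$ in \eqref{eq:slater} is at most $Ce^{-c/h}e^{-r_{jk}}$. The sum over pairs is $O(Ne^{-c/h})$.

\emph{Step 2: direct terms.} Let $\E$ be the expectation for the positions in the state $\varrho^\otimes$, and write $x_j=a_j+u_j$ with $u_j\in\mathcal V$. The density of $(u_j,u_k)$ is at most $C\Phi(u_j)^2\Phi(u_k)^2$. By \eqref{eq:orb}, for all $j,k$, including $j=k$,
\begin{equation}\label{eq:mom}
\E|u_j|^3\le Ch^{3/2},\qquad\E[u_j\otimes u_k]=h\tr\varrho\,(y_j\otimes y_k)+O(e^{-c/h}).
\end{equation}
Let $\mathcal R_{jk}$ be the remainder in the second order Taylor expansion of $W(a_j-a_k+u_j-u_k)$ around $a_j-a_k$. The linear terms cancel in the sum over pairs, because the lattice is a critical point. Thus
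\[
\cE(X)=Ne(\Lambda_N)+\frac12\,u\cdot\cD u+\sum_{j<k}\mathcal R_{jk}.
\]
If $|u_j|,|u_k|\le r_{jk}/4$, Lemma~\ref{lem:sums} gives $|\mathcal R_{jk}|\le c_{jk}|u_j-u_k|^3$ with $\sum_kc_{jk}\le C$. By \eqref{eq:mom} these events contribute $O(Nh^{3/2})$ in total. Otherwise we use
\[
|\mathcal R_{jk}|\le|W(x_j-x_k)|+C(1+|u_j|^2+|u_k|^2).
\]
Say $|u_j|>r_{jk}/4\ge d/8$. We integrate first in $u_k$, using \eqref{eq:Wint} and the first bound in \eqref{eq:Phi}, and then in $u_j$, using the second bound. The result is at most $Ce^{-c/h}e^{-r_{jk}/4}$, which sums to $O(Ne^{-c/h})$. Finally, \eqref{eq:mom} and $\|\cD\|_0\le C$ give $\E[u\cdot\cD u]=h\tr\varrho\,(y\cdot\cD y)+O(Ne^{-c/h})$.
\end{proof}

\section{Proof of Theorems \ref{thm:main}, \ref{thm:low} and \ref{thm:rec}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:low}]
We may assume that the liminf is finite and, passing to a subsequence, that it is a limit. Fix $T$ in \eqref{eq:U} and $\eps\in(0,1)$. By \eqref{eq:Upos}, the measures $|\psi|^2$ satisfy $\E\,\cU\le ChN$, and $\cK=\sum_j\|b_j\psi\|^2\le C\mu N$. In particular Lemma~\ref{lem:traces} applies. Take $q,\eta,\xi$ from Lemma~\ref{lem:newton}. Let $I$ be a compact interval, independent of $N$ and $X$, containing the spectrum of $\Sigma$ and the range of $s(k)$.

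With $r=\sqrt{1+\mu s^2}$, the functions
\[
S_0(s)=\frac s{2r},\qquad G_0(s)=\frac{s^2}{2r(1+r)}
\]
satisfy
\[
0\le\mu G_0<\tfrac12,\qquad S_0^2=G_0(1-\mu G_0),\qquad sS_0-G_0=Z_\mu .
\]
If we add a small positive constant to $G_0$, all the inequalities in \eqref{eq:SG} hold strictly on $I$. By uniform approximation there are polynomials $S,G$ that satisfy \eqref{eq:SG} and $sS(s)-G(s)\ge Z_\mu(s)-\eps$ on $I$. Now \eqref{eq:Upos}, \eqref{eq:newton} and Lemma~\ref{lem:unc}, applied to $S(\Sigma)$ and $G(\Sigma)$, give
\[
\frac{\langle\psi,H\psi\rangle-Ne(\Lambda)}{hN}\ge\frac1N\Bigl(\frac\cK\mu+\frac{\E|\xi|^2}{2h}\Bigr)\ge\frac1N\,\E\bigl[\dv(S(\Sigma)\xi)-\tr G(\Sigma)\bigr]-C\sqrt h .
\]
By Lemma~\ref{lem:traces}, the limit of the right-hand side is at least $\int_{\BZ}Z_\mu(s(k))\,dk-\eps$. The choice of $q$ ensures that $|s(k)-\tr\sqrt{D_v(k)}|\le2\eps$. Letting $\eps\to0$ we obtain the lower bound $z_v(\mu)$, and we conclude by letting $T\to\infty$.
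\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rec}]
Take $\Lambda_N$ from Section~\ref{sec:lattice}. For fixed $\delta$ and $M$, Propositions~\ref{prop:trunc} and~\ref{prop:pot}, together with \eqref{eq:riemann} and \eqref{eq:slater}, give
\[
\limsup\frac{\tr\varrho^\wedge H-Ne(\Lambda_N)}{hN}\le\int_{\BZ}Z_\mu\Bigl(\tr\sqrt{D_w(k)+\delta}\Bigr)\,dk+\frac{C_\delta}{\sqrt M}.
\]
Some normalized vector in the range of $\varrho^\wedge$ has energy at most $\tr\varrho^\wedge H$. We let $M\to\infty$, then $\delta\to0$, and take a diagonal sequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $r_N=e(\Lambda_N)-e(\Lambda)$. For a fixed $\mu$, a failure of \eqref{eq:main} for every choice of $h_0,N_0$ would produce a sequence contradicting Theorem~\ref{thm:low} or Theorem~\ref{thm:rec}. The energy $E_N(h,\mu)$ is nonincreasing in $\mu\in[0,\infty)$ and $z_w$ is continuous, so a finite grid of values of $\mu$ gives the uniformity on $[0,\mu_0]$.

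For the Coulomb potential, the energy per particle in units of $e^2/\ell$ is $\sqrt h\,E_N/N$. Since $h=\nu/2\pi$ and $Z_0(s)=s^2/4$, letting $N\to\infty$ in \eqref{eq:main} yields \eqref{eq:LG}.
\end{proof}

\section*{Appendix: proof of Lemma \ref{lem:sums} and Lemma \ref{lem:orb}}
\addcontentsline{toc}{section}{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:sums}]
For a planar lattice $L$ with minimal distance at least $c_0$, counting points in annuli gives
\[
\sum_{a\in L\setminus\{0\}}e^{-s|a|^2}\le Cs^{-1}e^{-cs}\qquad\text{for all }s>0,
\]
with constants depending only on $c_0$. We also have $|\nabla^pg_t|\le Ct^{p/2}g_{t/2}$. So the sum in (i) is at most $Ct^{p/2-1}e^{-ct}\le C/(1+t)$, and $|e_t(L)|\le C/t$. The reciprocal lattice $L^*$ is a rotation of $2\pi L$, and Poisson summation gives
\[
e_t(L)=-\frac12+\frac\pi{2t}\sum_{k\in L^*\setminus\{0\}}e^{-|k|^2/4t},
\]
which is bounded. This proves (i).

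Let $0\le p\le3$. Since $\Gamma^*=N^{-1/2}\Gamma_1^*$, Poisson summation also gives
\[
|\nabla^pW_t|\le\frac\pi{tN}\sum_{k\in\Gamma^*\setminus\{0\}}|k|^pe^{-|k|^2/4t}\le Ct^{p/2},
\]
which we use for $t\le1$. For $t\ge1$, the definition of $W_t$ gives directly
\[
|\nabla^pW_t(x)|\le Ct^{p/2}e^{-t|x|_\T^2/4}+C/t .
\]
Integrating against $\sigma$ proves the bounds in (ii). For $p=2,3$ and $x\notin\Gamma$, the sum over $\gamma$ and the integral in $t$ converge absolutely, as in (i), so they can be exchanged.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:orb}]
We have $|f_\alpha^h(u)|\le Ch^{-1/2}e^{-|u|^2/(5h)}$. The functions
\[
\phi^0_{j\alpha}=\sum_{\gamma\in\Gamma}c_\gamma\tau_\gamma\tau_{a_j}f^h_\alpha
\]
belong to the one-particle space and lie in the same Landau level as $f_\alpha$. They satisfy \eqref{eq:orb}, because $|u-\gamma|\ge\max\{|u|,|\gamma|/2\}$ for $u\in\mathcal V$. Their Gram matrix $I+B$ has entries
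\[
\langle\phi^0_{j\alpha},\phi^0_{k\beta}\rangle=\sum_\gamma c_\gamma\bigl\langle\tau_{a_j}f^h_\alpha,\tau_\gamma\tau_{a_k}f_\beta^h\bigr\rangle_{L^2(\R^2)} .
\]
The terms with $j=k$ and $\gamma=0$ give the identity. Each of the others is bounded by $Ce^{-|a|^2/(10h)}$, where $a=a_j-a_k-\gamma\in\Lambda_N\setminus\{0\}$. Therefore
\[
\|B\|_*:=\max_{j,\alpha}\sum_{k,\beta}|B_{j\alpha,k\beta}|\,e^{|a_j-a_k|_\T}\le Ce^{-c/h}.
\]
This norm is submultiplicative. By the binomial series, $(I+B)^{-1/2}=I+B'$ with $B'$ Hermitian and $\|B'\|_*\le Ce^{-c/h}$. Following L\"owdin \cite{Low}, we set
\[
\phi_{j\alpha}=\phi^0_{j\alpha}+\sum_{k,\beta}B'_{k\beta,j\alpha}\,\phi^0_{k\beta}.
\]
This family is orthonormal. Different Landau levels are orthogonal, so $B$ and $B'$ do not connect them, and $\phi_{j\alpha}$ stays in the level of $f_\alpha$. Since $|\phi^0_{k\beta}(x)|\le Ch^{-1/2}e^{-|x-a_k|_\T}$, the last sum is at most $Ch^{-1/2}\|B'\|_*\,e^{-|x-a_j|_\T}$. This proves \eqref{eq:orb}.
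\end{proof}

\end{document}
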